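\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{remark}{section}
\numberwithin{proposition}{section}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\Sp{\mathbb{S}^{d-1}}
\newcommand\ii{\textnormal{i}}
\newcommand\ee{\textnormal{e}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\mm{\mathfrak m}
\newcommand\jj{\mathbf j}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Span{span}

\title[Classification of self-similar profiles]{Uniqueness and classification of self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations}
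\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite energy self-similar blow-up profiles of $\ii\partial_tu+\Delta u+|u|^{p-1}u=0$ on $\R^d$ at the lowest mass levels, for $p$ slightly above the mass critical exponent. Neither symmetry nor closeness to a soliton is assumed. In every dimension, the profile of Bahri, Martel and Rapha\"el is the unique one of least renormalized mass, and there is exactly one other up to slightly more than twice the mass of the ground state. In dimension one, the classification extends to any bounded mass. In all dimensions, profiles of bounded mass split into solitary waves and obey the same exponential bifurcation law at leading order.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The slightly supercritical problem}
This paper concerns the focusing equation
\begin{equation}\label{NLS}
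\ii\partial_tu+\Delta u+|u|^{p-1}u=0,\quad x\in\R^d,\quad d\ge1,
\end{equation}
for $p$ slightly larger than $p_*=1+\frac4d$, so that the scaling index $s_c=\frac d2-\frac2{p-1}$ is small and positive.

\medskip
\noindent\emph{-- Profiles.} For $b>0$ and $\omega\in\R$, the function
\begin{equation}\label{ansatz}
u(t,x)=(2b(T-t))^{-\frac1{p-1}-\frac{\ii\omega}{2b}}\,\Psi\bigg(\frac x{\sqrt{2b(T-t)}}\bigg)
\end{equation}
solves \eqref{NLS} if and only if
\begin{equation}\label{eq:Psi}
\Delta\Psi-\omega\Psi+\ii b\Big(\frac2{p-1}\Psi+x\cdot\nabla\Psi\Big)+|\Psi|^{p-1}\Psi=0 .
\end{equation}
A \emph{profile} is a triple $(b,\omega,\Psi)$ satisfying \eqref{eq:Psi}, with $\Psi\ne0$ of finite energy: $\Psi\in L^{p+1}$ and $\nabla\Psi\in L^2$.

\medskip
\noindent\emph{-- Symmetries.} Two profiles are \emph{equivalent} if they differ by a constant phase, an element of $O(d)$ and a scaling $(b,\omega,\Psi)\mapsto(\lambda^2b,\lambda^2\omega,\lambda^{\frac2{p-1}}\Psi(\lambda\,\cdot))$.

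\medskip
\noindent\emph{-- Mass.} We measure the size of a profile by its renormalized \emph{mass}
\[
\mm(\Psi)=\lim_{R\to\infty}R^{-2s_c}\int_{|x|<R}|\Psi|^2 .
\]
This limit always exists (see \S\ref{S:laws}) and is invariant under equivalence. It gives the strength of the singularity, since $\int_{|x|<R}|u(t)|^2\to\mm(\Psi)R^{2s_c}$ as $t\uparrow T$.

\medskip
\noindent\emph{-- Solitary waves.} A \emph{solitary wave} is a non zero complex-valued $H^1$ solution of $\Delta U-U+|U|^{p_*-1}U=0$. Up to translations, there is a unique positive one \cite{Kwong}. It is radial, is denoted by $Q$, and satisfies $Q(r)\sim\kappa r^{-\frac{d-1}2}\ee^{-r}$ with $\kappa>0$. The functions $\ee^{\ii\gamma}Q(\cdot-y)$ are the \emph{ground states}. For $d=1$ there is no other solitary wave.

\subsection{Known self-similar profiles} The previous results fall into three groups.

\medskip
\noindent\emph{-- Existence.} Confirming the formal analysis in \cite{SS}, Bahri, Martel and Rapha\"el \cite{BMR} constructed for $0<s_c\ll1$ a radial profile $(b,1,\Psi)$ such that, as $p\downarrow p_*$,
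\begin{equation}\label{BMR}
\|\Psi-Q\|_{\dot H^1}\to0,\qquad s_c\sim\frac{\kappa^2}{N_c}\,b^{-1}\ee^{-\frac\pi b},\qquad N_c=\int_0^\infty Q^2r^{d-1}dr .
\end{equation}
Away from $p_*$, computer-assisted constructions are given in \cite{DF,DL,DS}.

\medskip
\noindent\emph{-- Multiplicity.} Many other profiles are observed numerically \cite{BCR}. Radial multi-bump profiles are obtained in \cite{RK2} for the cubic equation in non integer dimension close to $2$, and eight profiles are validated in \cite{DF} for $d=1$, $p=5.6$. Chapman, Kavousanakis, Charalampidis, Kevrekidis and Kevrekidis \cite{C1,C2} describe multi-peak profiles for $d=1,2$, including non radial ones, by numerics and formal asymptotics.

\medskip
\noindent\emph{-- Uniqueness.} The proof in \cite{BMR} ends with the Brouwer theorem, and does not give uniqueness even among radial profiles near $Q$. Local uniqueness for the radial cubic equation in dimension close to $2$ is studied in \cite{KL,RK}. The stability results of Merle, Rapha\"el and Szeftel \cite{MRS} and of Li \cite{Li1,Li2} describe the flow in neighborhoods of one approximate or exact profile. A classification is known for the explicitly solvable model with a point nonlinearity \cite{HL}. We are not aware of any for \eqref{eq:Psi}.

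\subsection{Statement of the results}
Our main result turns the existence theorem of \cite{BMR} into an exact count.

\begin{theorem}[Classification of profiles for $0<s_c\ll1$]\label{th:1}
Set $\Lambda_1=\infty$. For each $d\ge2$ there exists $\Lambda_d\in(2,3)$ such that the following holds for all $d\ge1$. For any non integer $\Lambda\in(0,\Lambda_d)$ there exists $\epsilon>0$ such that, if $0<p-p_*<\epsilon$, there are up to equivalence exactly $\lfloor\Lambda\rfloor$ profiles with
\[
\mm(\Psi)\le\Lambda\|Q\|_{L^2}^2 .
\]
They can be written $(b_k,1,\Psi_k)$, $1\le k\le\lfloor\Lambda\rfloor$, where $b_k\to0$ as $p\downarrow p_*$ and:
\begin{enumerate}
\item[\rm1.] \emph{Law for $b_k$:} for some $C_{d,k}>0$, with $C_{d,1}=\kappa^2/N_c$,
\[
s_c\sim C_{d,k}\,b_k^{-1}\big(b_k^2|\log b_k|^d\big)^{1-k}\ee^{-\frac\pi{b_k}} .
\]
\item[\rm2.] \emph{Shape:} $\mm(\Psi_k)\to k\|Q\|_{L^2}^2$ and $\|\Psi_k-\sum_{j=1}^kQ(\cdot-t_je_1)\|_{\dot H^1}\to0$, where $t_{k+1-j}=-t_j$ and $t_{j+1}-t_j\sim2|\log b_k|$.
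\item[\rm3.] \emph{Symmetry:} $\Psi_k$ is even in $x_1$ and radial in $(x_2,\dots,x_d)$. The function $\Psi_1$ is radial and is, up to a phase, the profile of \cite{BMR}.
\end{enumerate}
\end{theorem}

It rests on the following description, valid at any bounded mass in any dimension.

\begin{theorem}[Resolution into solitary waves]\label{th:2}
Let $d\ge1$, $p_n\downarrow p_*$, and let $(b_n,\omega_n,\Psi_n)$ be profiles for the exponents $p_n$ with $\sup_n\mm(\Psi_n)<\infty$. Then $\omega_n>0$ for large $n$. Rescale so that $\omega_n=1$. Then $b_n\to0$ and, along a subsequence, there exist $k\ge1$, solitary waves $U_1,\dots,U_k$ and points $y_j^n$ such that
\[
|y_i^n-y_j^n|\to\infty\quad(i\ne j),\qquad Y_n:=\max_j|y_j^n|=O(|\log b_n|),
\]
\[
\Big\|\Psi_n-\sum_jU_j(\cdot-y_j^n)\Big\|_{\dot H^1}\to0,\qquad\mm(\Psi_n)\to\sum_j\|U_j\|_{L^2}^2,
\]
and
\begin{equation}\label{univ}
\log s_c=-\frac\pi{b_n}+|\log b_n|+(2+o(1))Y_n+O(1).
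\end{equation}
In particular, $b_n|\log s_c|\to\pi$.
\end{theorem}

In the radial class, the correspondence with solitary waves is one-to-one at any mass, provided that they are non degenerate.

\begin{theorem}[Radial profiles]\label{th:3}
Let $d\ge2$. If the $\Psi_n$ in Theorem~\ref{th:2} are radial, then $k=1$ and one can take $y_1^n=0$ and $U_1$ radial. Conversely, let $U$ be a real radial solitary wave such that $-\Delta+1-p_*|U|^{p_*-1}$ has no radial kernel. Then there is $\epsilon_1>0$ such that, for all $p>p_*$ close enough to $p_*$, there is up to a phase exactly one radial profile $(b,1,\Psi)$ with $\|\Psi-U\|_{\dot H^1}<\epsilon_1$.
\end{theorem}

\noindent\textbf{Comments on the results.}

\medskip
\noindent\emph{1. Sharp uniqueness threshold.} For any $\Lambda\in(1,2)$, the profile of \cite{BMR} is the only one of mass at most $\Lambda\|Q\|_{L^2}^2$, among all $b>0$, all $\omega\in\R$ and all finite energy functions. Uniqueness fails for every $\Lambda>2$. For $d\ge2$, the second profile is not radial. For $d=1$, all profiles of bounded mass are even. The existence of $\Psi_k$ for $k\ge2$, predicted in \cite{C1,C2}, comes out of the proof; the main point is that there are no others.

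\medskip
\noindent\emph{2. Energy instead of mass.} With the normalization $\omega=1$ of \cite{BMR}, a bound on $\|\nabla\Psi\|_{L^2}$ implies a bound on the mass (Remark~\ref{rk}). The ratio $\|\nabla U\|_{L^2}/\|U\|_{L^2}$ is the same for all solitary waves. By Theorem~\ref{th:2}, Theorem~\ref{th:1} therefore also holds under the condition $\omega=1$, $\|\nabla\Psi\|_{L^2}^2\le\Lambda\|\nabla Q\|_{L^2}^2$.

\medskip
\noindent\emph{3. What is not proved.} The number $\epsilon$ depends on $\Lambda$, so we do not describe all the profiles for one fixed $p$, and we obtain no uniqueness when $s_c$ is not small. For $d\ge2$, Theorem~\ref{th:2} ties the count at higher mass to the classification of solitary waves, which is open.

\subsection{Outline of the proof}
ODE methods are not available without symmetry. We replace them by the following three steps.

\medskip
\noindent{\bf step 1.} Compactness. The drift in \eqref{eq:Psi} makes $|\Psi|$ almost constant along long radial segments when $b|x|\gg1$, which prevents concentration there. A Liouville theorem at $p=p_*$ forces $b\to0$. Since profiles have zero energy, the solitary waves that they contain are at rest and carry the whole $\dot H^1$ norm (Sections~\ref{S:crit} and~\ref{S:comp}).

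\medskip
\noindent{\bf step 2.} The core. Up to exponentially small errors, a profile solves an elliptic equation with a truncated potential. If it is made of $k$ ground states, with $d=1$ or $k\le2$, then their phases agree and their positions minimize a strictly convex function (Section~\ref{S:trunc}).

\medskip
\noindent{\bf step 3.} Monotonicity of the law. As in \cite{BMR}, we replace $s_c$ by a free parameter $\sigma$. For each $b$, the core extends to an outgoing solution for exactly one value $\sigma=\Sigma(b)$. A flux identity (Section~\ref{S:law}) gives $\Sigma$ and shows that $\Sigma'/\Sigma\sim\pi b^{-2}$. Hence $\Sigma(b)=s_c$ has exactly one root (Section~\ref{S:match}).

\subsection*{Notation}
We set $f(u)=|u|^{p-1}u$, with real derivative $f'$, and
\[
q=p+1,\quad\beta=\frac d2-\frac dq,\quad\ell=|\log b|,\quad\langle x\rangle=(1+|x|^2)^{\frac12},\quad c_d=\tfrac12(2\pi)^{-\frac{d-1}2}.
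\]
The exponent $p\ge p_*$ is always close to $p_*$, so $\beta\ge\frac13$ stays away from $1$. The constants $C,c>0$ and those implied by $\lesssim$ do not depend on $p$ or $b$. We write $\|\cdot\|_r$ for the $L^r$ norm, $\langle u,v\rangle=\int u\bar v$ and $(u,v)=\Re\langle u,v\rangle$. Orthogonality refers to $(\cdot,\cdot)$. We fix a smooth radial cut-off $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. We also fix $\mu\in(\frac1{p_*},1)$ and $\delta>0$ with $\mu^2+\delta^2<1$. Finally, for $\theta\in\Sp$,
\[
\cB F(\theta)=c_d\int\ee^{\theta\cdot x}F(x)\,dx,\qquad\kappa_V=\cB f(V).
\]
The asymptotics of the kernel of $(1-\Delta)^{-1}$ give $\kappa_Q\equiv\kappa$.

\section{The outgoing resolvent}

\subsection{Integral formulation}
Let $P=\ee^{\ii b|x|^2/4}\Psi$ and $H=-\Delta-\frac{b^2|x|^2}4$. Then \eqref{eq:Psi} reads
\[
(H+\omega+\ii b\sigma)P=f(P),\qquad\sigma=s_c .
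\]
Mehler's formula (see \cite{Carles}) is
\begin{equation}\label{Mehler}
\ee^{-\ii sH}=M_s\exp\Big(\ii\frac{\sinh bs}b\Delta\Big)M_s,\qquad M_s=\exp\Big(\frac{\ii b}4\tanh\Big(\frac{bs}2\Big)|x|^2\Big).
\end{equation}
It gives $\|\ee^{-\ii sH}\|\lesssim|b/\sinh bs|^\beta$, where in this section operator norms are from $L^{q'}$ to $L^q$. Hence, for $|\Im z|\le\frac b4$, the operators
\[
\cR(z)=\ii\int_0^\infty\ee^{-\ii sz}\ee^{-\ii sH}ds,\qquad\cE(z)=\frac12\int_\R\ee^{-\ii sz}\ee^{-\ii sH}ds
\]
are holomorphic in $z$ and of norm $O(b^{\beta-1})$. This continuation of the resolvent is used in \cite{Li1}, and the $L^{p+1}$ setting for self-similar solutions comes from \cite{CW}.

Both operators are equal to their transposes. On $\mathcal C_c^\infty$, integration in $s$ gives $\cR(z)(H+z)=I$ and $\cE(z)(H+z)=0$. By mollification, the first identity extends to compactly supported $v\in L^q$ with $\Delta v\in L^{q'}$. By transposition, $(H+z)\cR(z)=I$ and $(H+z)\cE(z)=0$ on $L^{q'}$.

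\begin{lemma}\label{le:duh}
Let $\sigma=s_c$ and $0\ne\Psi\in L^q$. Then $(b,\omega,\Psi)$ is a profile if and only if
\begin{equation}\label{eq:int}
P=\cR(\omega+\ii b\sigma)f(P).
\end{equation}
In particular, profiles satisfy $b^{1-\beta}\lesssim\|\Psi\|_q^{p-1}$.
\end{lemma}
\begin{proof}
Let $z=\omega+\ii b\sigma$. The group $T_s=\ee^{-\ii b|x|^2/4}\ee^{-\ii sH}\ee^{\ii b|x|^2/4}$ is the free flow in self-similar variables:
\[
(T_sF)(x)=\ee^{-dbs/2}(\ee^{\ii t\Delta}F)(\ee^{-bs}x),\qquad t=\frac{1-\ee^{-2bs}}{2b}.
\]
Equation \eqref{eq:int} means that $\Psi=\ii\int_0^\infty\ee^{-\ii sz}T_sf(\Psi)ds$.

Given a profile, write Duhamel's formula in $\mathcal S'$ for the solution \eqref{ansatz} with $T=\frac1{2b}$, between the times $t_0<0$ and $0$. As $t_0\to-\infty$, the integral term converges in $L^q$ to the above integral. The gradient of the linear term tends to $0$ in $L^2$, because $s_c<1$. An $L^q$ function with zero gradient vanishes, so \eqref{eq:int} holds.

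Conversely, \eqref{eq:int} implies \eqref{eq:Psi}, and $\Psi\in\mathcal C^2$ by subcritical elliptic regularity. Let $m(h)=\sup_{|y|\le h}\|\Psi(\cdot+y)-\Psi\|_q$. Translating $T_sF$ by $y$ amounts to translating $F$ by $\ee^{-bs}y$. Thus, for $h\le1$ and any $R$,
\[
m(h)\le C_b\sup_{|y|\le h}\|f(\Psi)(\cdot+y)-f(\Psi)\|_{q'}\le C_{b,R,\Psi}\,h+C_b\|\Psi\|_{L^q(|x|>R)}^{p-1}m(h).
\]
Taking $R$ large, we get $\nabla\Psi\in L^q$, and so $G=\nabla f(\Psi)\in L^{q'}$. Then $\nabla\Psi=\ii\int_0^\infty\ee^{-\ii sz-bs}T_sG\,ds$. Since $T_s$ is a unitary group,
\[
\|\nabla\Psi\|_2^2\lesssim\|G\|_{q'}^2\iint_{s,s'>0}\ee^{-(1-\sigma)b(s+s')}|s-s'|^{-\beta}ds\,ds'<\infty.\qedhere
\]
\end{proof}

\subsection{Weighted estimates}
In the rest of this section $b$ is small and $z\in\D=\{|z-1|\le\frac b4\}$. We introduce the Agmon distance \cite{Agmon}
\[
S(x)=\int_0^{|x|}\Big(1-b-\frac{b^2r^2}4\Big)_+^{\frac12}dr,\qquad S_\infty=\max S=\frac{\pi(1-b)}{2b},
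\]
and the truncated objects
\[
\cV=\tfrac14\min(b^2|x|^2,\delta^2),\quad\cR^\flat(z)=(-\Delta-\cV+z)^{-1},\quad\Gamma(V)=(-\Delta+1-\cV)V-f(V).
\]
Note that $\cR^\flat(z)$ and its $z$-derivatives are uniformly bounded from $H^{-1}$ to $H^1$.

\begin{lemma}\label{le:agmon}
For any fixed $t\in(0,1]$,
\begin{align}
\|\ee^{tS}\cR(z)\ee^{-tS}\|&\le b^{-C},\label{ag1}\\
\|\ee^{-S}\cE(z)\ee^{-S}\|&\le b^{-C}\ee^{-\frac\pi b},\label{ag2}\\
\|(\cR(z)-\cR^\flat(z))\ee^{-tS}\|&\le\ee^{-\frac cb}.\label{ag3}
\end{align}
By the Cauchy formula, the same bounds hold for $z$-derivatives when $|z-1|\le\frac b8$.
\end{lemma}
\begin{proof}
Let $w=\ee^{t(S_\infty-S)}\ge1$. Suppose that $u\in L^q$ and $(H+z)u=F\in L^{q'}$. Then $u\in H^1_{\rm loc}$, and $v=\chi(bx/2)wu$ satisfies
\[
\|\nabla v\|_2^2+\int\Big(\Re z-\frac{b^2|x|^2}4\Big)|v|^2-\int|\nabla(\chi w)|^2|u|^2=(\chi wF,v).
\]
Where $w>1$, we have $\chi=1$ and $\Re z-\frac{b^2|x|^2}4-|\nabla S|^2\ge\frac b2$. Therefore $b\|v\|_{H^1}^2\lesssim\|wF\|_{q'}\|v\|_{H^1}+\|u\|_{L^2(|x|<4/b)}^2$, and
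\[
\|wu\|_q\le b^{-C}(\|wF\|_{q'}+\|u\|_q).
\]
With $u=\cR F$ this gives $\|w\cR w^{-1}\|\le b^{-C}$, whose transpose is \eqref{ag1}. With $u=\cE G$ it gives $\|w\cE G\|_q\le b^{-C}\|\cE G\|_q$. Hence $w\cE$, its transpose $\cE w$, and finally $w\cE w$ have norm at most $b^{-C}$. For $t=1$ this is \eqref{ag2}.

For \eqref{ag3} we may assume $t\le\frac12$. Let $\|\ee^{tS}F\|_{q'}=1$ and $v=\cR^\flat F$. The same energy identity gives $\|\ee^{tS}v\|_{H^1}\lesssim1$. Thus $\tilde v=\chi(2bx/\delta)v$ satisfies
\[
\|\tilde v-v\|_q+\|(H+z)\tilde v-F\|_{q'}\le\ee^{-c/b}.
\]
We conclude from $\tilde v=\cR(H+z)\tilde v$.
\end{proof}

\begin{lemma}\label{le:kernel}
For $|x|,|y|\le\ell^2$, the kernel of $\cE(z)$ satisfies
\[
\ee^{\frac{\pi z}b}\cE(z;x,y)=c_d^2\int_{\Sp}\ee^{\theta\cdot(x+y)}d\theta+O\big(b^{\frac12}\ee^{|x+y|}\big).
\]
\end{lemma}
\begin{proof}
Tested against $\mathcal C_c^\infty$ functions, \eqref{Mehler} is holomorphic in the strip $-\frac\pi b<\Im s<0$, where $\Im\sinh bs<0$. It is continuous up to the real axis and is $O(\ee^{-db|\Re s|/2})$ at infinity. We move the line of integration into the strip and set $s=\ii(\zeta-\frac\pi b)$, $X=|x+y|$. This gives
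\[
\ee^{\frac{\pi z}b}\cE(z;x,y)=\frac1{2\ii}\int_{\Re\zeta=1}\Big(\frac b{4\pi\sin b\zeta}\Big)^{\frac d2}\exp\Big(z\zeta+\frac{bX^2}8\cot\frac{b\zeta}2-\frac{b|x-y|^2}8\tan\frac{b\zeta}2\Big)d\zeta .
\]
Deform the contour into the circle $|\zeta|=r=1+\frac X2$, the two sides of $[-\frac1b,-r]$, and the two vertical half-lines issued from $-\frac1b$. The half-lines contribute $O(\ee^{-c/b})$. On the remaining part, $|b\zeta|\le1$ and the integrand is
\[
(4\pi\zeta)^{-\frac d2}\ee^{\zeta+\frac{X^2}{4\zeta}}\big(1+O(b\ell^4+b|\zeta|)\big).
\]
The exponential is bounded by $\ee^{1+X}$ on the circle and by $\ee^{-|\zeta|}$ on the cut. By Hankel's formula for $1/\boldsymbol\Gamma$, with $\boldsymbol\Gamma$ the Euler function, the integral equals, up to $O(b^{1/2}\ee^X)$,
\[
\frac\pi{(4\pi)^{d/2}}\sum_{n\ge0}\frac{(X^2/4)^n}{n!\,\boldsymbol\Gamma(n+\frac d2)}=\frac\pi{2(2\pi)^d}\int_{\Sp}\ee^{\theta\cdot(x+y)}d\theta.\qedhere
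\]
\end{proof}

\section{Rigidity at the mass critical exponent}\label{S:crit}

\subsection{Local conservation laws}\label{S:laws}
Consider a profile with $\sigma=s_c\ge0$. Set $\rho=|\Psi|^2$, $\jj=\Im(\bar\Psi\nabla\Psi)$, $e=\frac12|\nabla\Psi|^2-\frac1q|\Psi|^q$ and $G=\ii\omega\Psi+b(\frac2{p-1}\Psi+x\cdot\nabla\Psi)$. The equation reads $\Delta\Psi+f(\Psi)=-\ii G$. Multiplying it by $\bar\Psi$ and by $\bar G$, we obtain
\begin{align}
b\sigma\rho&=\nabla\cdot\big(\jj+\tfrac b2x\rho\big)=\nabla\cdot\Im(\bar P\nabla P),\label{id:M}\\
\omega\rho&=\tfrac12\Delta\rho-|\nabla\Psi|^2+|\Psi|^q-b\,x\cdot\jj,\label{id:R}\\
2b(1-\sigma)e&=\nabla\cdot\big(\Re(G\nabla\bar\Psi)-bxe\big).\label{id:E}
\end{align}
Since $\beta<1$, H\"older's inequality gives $\langle x\rangle^{-1}\Psi\in L^2$. Testing \eqref{id:E} with $\chi(x/R)$ and letting $R\to\infty$, we find that the energy vanishes:
\begin{equation}\label{E0}
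\|\nabla\Psi\|_2^2=\tfrac2q\|\Psi\|_q^q .
\end{equation}
Let $M(R)=\int_{|x|<R}\rho$. By \eqref{id:M}, and then by Young's inequality,
\begin{align}
(R^{-2\sigma}M)'&=-\frac2bR^{-1-2\sigma}\int_{|x|=R}\jj\cdot\frac x{|x|},\label{M1}\\
RM'&\le4\sigma M+\frac4{b^2R}\int_{|x|=R}|\nabla\Psi|^2.\label{M2}
\end{align}
The right-hand side of \eqref{M1} is integrable at infinity, so $\mm(\Psi)$ is well defined.

\subsection{A Liouville theorem}
Related statements, for radial solutions or near the mass of $Q$, are in \cite{JP,KW,MR}. We use the method of Froese and Herbst \cite{FH}.

\begin{lemma}\label{le:liou}
For $p=p_*$ there is no profile.
\end{lemma}
\begin{proof}
By \eqref{M2} with $\sigma=0$, we have $x\Psi\in L^2$. Thus $P\in H^1$ and $xP\in L^2$. Let $W=|P|^{p-1}$ and $A=x\cdot\nabla+\frac d2$. Let $\phi$ be radial, with $\nabla\phi=xg$ and $g\ge0$. The function $v=\ee^\phi P$ solves
\begin{equation}\label{eq:v}
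Hv+2gAv+(\omega+x\cdot\nabla g-|\nabla\phi|^2)v=Wv .
\end{equation}
For the weights below, we multiply by $\chi(x/R)\overline{Av}$ and let $R\to\infty$. With $h=\frac12x\cdot\nabla(|\nabla\phi|^2-x\cdot\nabla g)$, this gives
\begin{equation}\label{FH}
\|\nabla v\|_2^2+\frac{b^2}4\|xv\|_2^2+2\int g|Av|^2+\int h|v|^2=\frac{p-1}{p+1}\int\Big(\frac d2+x\cdot\nabla\phi\Big)W|v|^2,
\end{equation}
where the right-hand side is $(Wv,Av)$ integrated by parts.

\textbf{Step 1.} Let $\tau_\varepsilon=\langle x\rangle/(1+\varepsilon\langle x\rangle)$ and $\phi=m\log\tau_\varepsilon$. Then $h$ and $x\cdot\nabla\phi$ are bounded uniformly in $\varepsilon$. Since $W\in L^{(d+2)/2}$, we get $\|\nabla v\|_2^2+b^2\|xv\|_2^2\le C_m\|v\|_2^2$. Hence $v$ is bounded in $H^1$ by its $L^2$ norm on a ball independent of $\varepsilon$. Letting $\varepsilon\to0$, we find $\langle x\rangle^mP\in H^1$ for all $m$. The local boundedness estimate on the balls $B(x,\langle x\rangle^{-1})$ gives $|P(x)|\le C_P\langle x\rangle^{d/2}\|P\|_{L^2(B(x,1))}$, so $W$ decays faster than any power.

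\textbf{Step 2.} Let $\phi=m\tau_\varepsilon$. Now $h$ and $W\,x\cdot\nabla\phi$ are bounded uniformly in $\varepsilon$. The same argument gives $\ee^{m\langle x\rangle}P\in H^1$ for all $m$.

\textbf{Step 3.} This step also applies when $b=0$. Let $\phi=m\langle x\rangle$ with $m\ge1$. Then
\[
h\ge\frac{|x|^2}{\langle x\rangle^2}\Big(\frac{m^2}{\langle x\rangle^2}-\frac m{2\langle x\rangle}\Big)\ge-\frac1{16},\qquad(Wv,Av)\le2\int g|Av|^2+\frac1{8m}\int\langle x\rangle W^2|v|^2 .
\]
Thus $\|\nabla v\|_2\le C_P\|v\|_2$ uniformly in $m$. Pairing \eqref{eq:v} with $v$ then gives
\[
m^2\int|x|^2\langle x\rangle^{-2}|v|^2\le C_P\|v\|_2^2.
\]
As $m\to\infty$, the functions $v/\|v\|_2$ are bounded in $H^1$ and concentrate at the origin, which is impossible.
\end{proof}

\subsection{Two properties of solitary waves}
In this subsection $p=p_*$. If $U\in H^1$ solves $\Delta U-\omega'U+f(U)=0$ with $\omega'\in\R$, the Pohozaev identities and $\nabla\cdot\Im(\bar U\nabla U)=0$ give
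\begin{equation}\label{poh}
\|\nabla U\|_2^2=\tfrac2q\|U\|_q^q,\qquad\omega'\|U\|_2^2=\big(1-\tfrac2q\big)\|U\|_q^q,\qquad\Im\int\bar U\nabla U=0 .
\end{equation}
If $U\ne0$, then $\omega'>0$, and $\|U\|_2\ge\|Q\|_2$ by the sharp Gagliardo--Nirenberg inequality \cite{W}. Recall that solitary waves are $O(\ee^{-\alpha|x|})$ for all $\alpha<1$.

\begin{lemma}\label{le:sol}
Let $U$ be a solitary wave.
\begin{enumerate}
\item[\rm(i)] Either $U$ is a ground state, or $\|U\|_2^2>2\|Q\|_2^2$.
\item[\rm(ii)] $\kappa_U(\theta)\ne0$ for almost every $\theta\in\Sp$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that no function $\Re(\ee^{\ii\gamma}U)$ changes sign. By connectedness of the circle, one of them vanishes identically. Then $U$ is a constant multiple of a positive solution, hence a ground state. Otherwise some $g=\Re(\ee^{\ii\gamma}U)$ changes sign, and
\[
\|g_\pm\|_{H^1}^2=\int|U|^{p-1}g_\pm^2\le\|U\|_{L^q(\pm g>0)}^{p-1}\|g_\pm\|_q^2 .
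\]
The sharp Sobolev inequality $\|v\|_{H^1}^2\ge\|Q\|_q^{p-1}\|v\|_q^2$ is strict for $v=g_\pm$, since its optimizers are multiples of ground states and do not vanish. Hence $\|U\|_q^q>2\|Q\|_q^q$, and we use \eqref{poh}.

(ii) We may assume $d\ge2$. As $\kappa_U$ is real analytic, it suffices to exclude $\kappa_U\equiv0$. Assume this, and suppose that $U=O(\ee^{-\alpha|x|})$ with $p\alpha>1$. The Fourier transform of $f(U)$ is holomorphic in the tube $|\Im\zeta|<p\alpha$ and vanishes on $\ii\Sp$. Inside the tube, the smooth quadric $\{\zeta\cdot\zeta=-1\}$ is bounded and retracts onto $\ii\Sp$, which is a totally real submanifold of maximal dimension. So $\widehat{f(U)}$ vanishes on the quadric. Therefore $\hat U=\widehat{f(U)}/(1+\zeta\cdot\zeta)$ is holomorphic in the tube, with locally bounded $L^2$ norms on the planes $\Im\zeta={\rm const}$. By the Paley--Wiener theorem and elliptic regularity, $|U|+|\nabla U|=O(\ee^{-\alpha'|x|})$ for all $\alpha'<p\alpha$. By iteration, $U$ decays faster than any exponential. This contradicts Step 3 above.
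\end{proof}

\section{Profiles of bounded mass}\label{S:comp}

\subsection{Estimates away from the origin}
Let $\sigma=s_c$ and $n(y)=\|\Psi\|_{L^q(B(y,1))}$. In this subsection we consider profiles with $\|\nabla\Psi\|_2\lesssim1$. Then $\|\Psi\|_q\lesssim1$ by \eqref{E0}, and $b\lesssim1$ by Lemma~\ref{le:duh}.

\begin{lemma}\label{le:ray}
There is $\eta=\eta(d)\in(0,1)$ such that $n(y)^{p-1}\lesssim\langle by\rangle^{-2\eta}$, uniformly in $\omega$.
\end{lemma}
\begin{proof}
Let $\psi$ be the mollification of $\Psi$ at a scale $\varepsilon\le1$. By interpolation, $\|\Psi-\psi\|_q\lesssim\varepsilon^{1-\beta}$. Mollifying \eqref{eq:Psi}, we see that $\nabla\psi$ and $\ii b\,x\cdot\nabla\psi-\omega\psi$ are $O(\varepsilon^{-N})$ in $L^\infty$, for some $N=N(d)$. Since $\omega$ is real, also $b\,x\cdot\nabla|\psi|=O(\varepsilon^{-N})$.

Let $h=|\psi(y)|$ and $r=c\varepsilon^Nh$. Then $|\psi|\ge\frac h4$ on $\{tx:x\in B(y,r),\ 1\le t\le1+br\}$, a set of measure $\gtrsim r^db|y|$. Hence $h^{q+d}\varepsilon^{Nd}b|y|\lesssim1$. For $b|y|$ large, we conclude by taking for $\varepsilon$ a small negative power of $b|y|$.
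\end{proof}

From now on $8\sigma\le\eta$. The Sobolev inequality on unit balls gives, for any $\Omega\subset\R^d$,
\begin{equation}\label{key}
\int_\Omega|\Psi|^q\lesssim\sup_{\dist(y,\Omega)<1}\big(\langle by\rangle^\eta n(y)^{p-1}\big)\int_{\dist(x,\Omega)<2}\langle bx\rangle^{-\eta}(|\nabla\Psi|^2+\rho).
\end{equation}
By Lemma~\ref{le:ray}, the quantity in the supremum is $O(n(y)^{(p-1)/2})$.

\begin{lemma}\label{le:mass}
If $\omega=1$ and $0\le r_0\le\frac1b$, then
\[
\int_{|x|>r_0}\langle bx\rangle^{-\eta}\rho\lesssim\int_{|x|>r_0}(|\nabla\Psi|^2+|\Psi|^q)+\int_{|x|=r_0}|\Psi||\nabla\Psi|+\sigma M(r_0),
\]
the last two terms being absent if $r_0=0$.
\end{lemma}
\begin{proof}
Integrating \eqref{id:R} against $\chi(bx)^2$ over $|x|>r_0$ and using Young's inequality, we bound $M(\frac1b)-M(r_0)$ by the right-hand side. For $R\ge\frac1b$, \eqref{M2} gives
\[
M(R)\le(bR)^{4\sigma}\Big(M\big(\tfrac1b\big)+4\int_{|x|>1/b}|\nabla\Psi|^2\Big).
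\]
Subtract $M(r_0)$, use $(bR)^{4\sigma}-1\le4\sigma(bR)^{4\sigma}\log(bR)$, and sum over dyadic shells.
\end{proof}

\begin{remark}\label{rk}
Take $r_0=0$ and integrate \eqref{M1} over $(\frac1b,\infty)$. We find that $\omega=1$ and $\|\nabla\Psi\|_2\lesssim1$ imply $\mm(\Psi)\lesssim1$.
\end{remark}

\subsection{Decomposition into solitary waves}
We say that $V\in H^1$ is a \emph{core} of $(\sigma,P)$, with centers $y_1,\dots,y_k$, if $Y=\max|y_j|\lesssim\ell$ and
\begin{equation}\label{core}
|\sigma|+\|P-V\|_q+\|\Gamma(V)\|_{H^{-1}}\le\ee^{-\frac cb},\qquad|V|\lesssim\sum_j\ee^{-\mu|x-y_j|}.
\end{equation}

\begin{proposition}\label{pr:comp}
The conclusions of Theorem~\ref{th:2} that precede \eqref{univ} hold. Moreover, $(s_c,P_n)$ has a core $V_n$, with centers $y_j^n$, such that $V_n-\sum_jU_j(\cdot-y_j^n)\to0$ in $H^1$.
\end{proposition}
\begin{proof}
We drop the index $n$ and extract subsequences freely.

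\textbf{Step 1.} Non vanishing. We first use the scaling to impose $\|\nabla\Psi\|_2=1$. Let $K=\sup_{R\ge1/b}R^{-2\sigma}M(R)<\infty$. Integrating \eqref{M1} over $(R,\infty)$ and using the Cauchy--Schwarz inequality on dyadic shells, we get $K\le\mm(\Psi)+CK^{1/2}$. Hence
\begin{equation}\label{massA}
M(R)\lesssim R^{2\sigma}\ \text{ for }R\ge\tfrac1b,\qquad\int\langle bx\rangle^{-\eta}(|\nabla\Psi|^2+\rho)\lesssim A:=1+b^{-2\sigma}.
\end{equation}
By \eqref{E0} and \eqref{key}, there is $y$ such that $\langle by\rangle^\eta n(y)^{p-1}\gtrsim A^{-1}$. Lemma~\ref{le:ray} then bounds $\langle by\rangle$ and $n(y)^{-1}$ by powers of $A$. The Gagliardo--Nirenberg inequality gives $\int\chi(x-y)^2\rho\gtrsim n(y)^C$. Testing \eqref{id:R} with $\chi(x-y)^2$ bounds $\omega$. In summary,
\begin{equation}\label{nonvan}
\langle by\rangle+n(y)^{-1}+\|\Psi\|_{L^2(B(y,2))}^{-1}+|\omega|\lesssim A^C .
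\end{equation}

\textbf{Step 2.} The number $A$ is bounded. Otherwise $b\to0$, $\sigma\ge1/\ell$ and $A=b^{-o(1)}$. Let $x'=x-y$. On the ball $|x'|<b^{-1/2}$, we have $\|P\|_{H^1}\le b^{-o(1)}$ and
\[
-\Delta P+\omega'P=f(P)+gP,\qquad\omega'=\omega-\tfrac14b^2|y|^2,
\]
with $|\omega'|\le b^{-o(1)}$ and $|g|\le b^{1-o(1)}\langle x'\rangle$. For a small fixed $\tau>0$, let $w=\langle b^{1/8}x'\rangle^{-\tau}\chi(b^{1/4}x')$. Then $|\Delta w|\lesssim b^{1/4}$ and $|x'||\nabla w|\le\tau w+Cb^{\tau/8}$. Let $I_1,I_2,I_3$ be the integrals of $|\nabla P|^2,|P|^2,|P|^q$ against $w$. The multipliers $w\bar P$ and $w(x'\cdot\nabla+\frac d2)\bar P$ give
\[
I_1+\omega'I_2=I_3+O(b^c),\qquad I_1-\beta I_3=O(\tau)(I_1+|\omega'|I_2+I_3)+O(b^c).
\]
Since $\beta<1$, for small $\tau$ we get $\omega'I_2\ge\frac{1-\beta}2I_3-Cb^c$. By \eqref{nonvan}, $\omega'\ge b^{o(1)}$.

Divide the ball into concentric annuli of width $b^{-1/4}$. On one of them, other than the innermost, $\int|P|^q\lesssim b^{1/4}$. For any cut-off $\zeta$ supported there,
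\[
\|\nabla(\zeta P)\|_2^2+\omega'\|\zeta P\|_2^2\le\|P\nabla\zeta\|_2^2+b^c\|\zeta P\|_{H^1}^2 .
\]
We apply this to successive powers of a cut-off with gradient $O(b^{1/4})$. Each application gains a factor $b^{1/4-o(1)}$, so $\|P\|_{H^1}\le b$ on the middle third of the annulus. Testing \eqref{id:M} with a cut-off whose gradient is supported there, we obtain $b\sigma\int_{B(y,2)}\rho\lesssim b^2$. This contradicts \eqref{nonvan} and $\sigma\ge1/\ell$.

\textbf{Step 3.} Extraction of the solitary waves. By \eqref{nonvan}, $\omega\to\omega_\infty$. If $b$ did not tend to $0$, then $y$ would be bounded, and a weak limit of $\Psi$ would contradict Lemma~\ref{le:liou}. Thus $b\to0$.

Call \emph{bubble} a non zero weak $H^1_{\rm loc}$ limit $\Phi$ of translates $\Psi(\cdot+y)$. Step 1 provides one. For any bubble, Lemma~\ref{le:ray} allows us to assume $by\to2\xi$, and $\Phi\in H^1$ by \eqref{massA}. The function $U=\ee^{\ii\xi\cdot x}\Phi$ solves $\Delta U-(\omega_\infty-|\xi|^2)U+f(U)=0$ with $p=p_*$. By \eqref{poh},
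\[
\omega_\infty>0,\qquad\|\Phi\|_2\ge\|Q\|_2,\qquad\|\nabla\Phi\|_2^2=\|\nabla U\|_2^2+|\xi|^2\|U\|_2^2 .
\]
By \eqref{massA}, $\limsup M(R/b)$ is bounded independently of $R$. So there is a largest number $k$ of bubbles $\Phi_j$ with mutually diverging centers $y_j$. By maximality, $n(y)\to0$ whenever $\min_j|y-y_j|\to\infty$. Applying \eqref{key} outside large balls around the $y_j$, we get $\|\Psi\|_q^q\to\sum\|U_j\|_{p_*+1}^{p_*+1}$. Then \eqref{E0}, \eqref{poh} and weak lower semicontinuity give
\[
\sum_j\|\nabla U_j\|_2^2=\lim\|\nabla\Psi\|_2^2\ge\sum_j\big(\|\nabla U_j\|_2^2+|\xi_j|^2\|U_j\|_2^2\big).
\]
Hence $by_j\to0$ for all $j$, and $\Psi-\sum U_j(\cdot-y_j)\to0$ in $\dot H^1$. We now rescale to $\omega=1$.

\textbf{Step 4.} Interior decay. On $|x|\le2\delta/b$, elliptic regularity shows that $P$ is bounded in $\mathcal C^1$ and small far from the $y_j$. By Kato's inequality, $\Delta|P|\ge\mu^2|P|$ in this ball, outside balls of fixed radius around the $y_j$. We compare $|P|$ with a multiple of $\sum\ee^{-\mu|x-y_j|}+\ee^{c(\langle x\rangle-2\delta/b)}$. The last term is negligible for $|x|\le3r_0$, if $r_0=c_0/b$ with $c_0<\delta/3$ small. Thus
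\begin{equation}\label{ptw}
|P|+|\nabla P|\lesssim\sum_j\ee^{-\mu|x-y_j|}\qquad\text{for }|x|\le2r_0 .
\end{equation}
Integrating \eqref{id:M} over $|x|<r_0$ gives $\sigma\le\ee^{-c/b}$.

Suppose that $Y=|y_1|\to\infty$ and let $\theta=y_1/Y$. Some $t\in[0,Y]$ is at distance at least $\frac Y{2k}$ from all the numbers $\theta\cdot y_j$. Let $\chi_1$ increase smoothly from $0$ to $1$ on $[0,1]$. Multiply the equation of $P$ by $\zeta\,\theta\cdot\nabla\bar P$, where $\zeta=\chi_1(\theta\cdot x-t)\chi(x/r_0)$. We find
\[
b^2Y\lesssim b^2\int\zeta\,(\theta\cdot x)\rho\lesssim\int|\nabla\zeta|(|\nabla P|^2+\rho)+\sigma\lesssim\ee^{-cY}+\ee^{-\frac cb}.
\]
Hence $Y\lesssim\ell$.

\textbf{Step 5.} The exterior region. Let $\Omega=\{|x|>r_0\}$ and $X=\int_\Omega|\Psi|^q$. Integrating \eqref{id:E} over $\Omega$ and using \eqref{ptw}, we get $\int_\Omega|\nabla\Psi|^2\lesssim X+\ee^{-c/b}$. Lemma~\ref{le:mass} gives the same bound for $\int_\Omega\langle bx\rangle^{-\eta}\rho$. By \eqref{key}, $X\le o(1)(X+\ee^{-c/b})$, so the three integrals are $O(\ee^{-c/b})$. Then \eqref{M1} and \eqref{ptw} yield
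\[
\mm(\Psi)=r_0^{-2\sigma}M(r_0)+o(1)\to\sum_j\|U_j\|_2^2 .
\]
Finally, $V=\chi(x/r_0)P$ satisfies \eqref{core}. Its convergence follows from Step 3 and \eqref{ptw}, since $\ee^{\ii b|x|^2/4}\to1$ in $\mathcal C^1(|x|\le\ell^2)$.
\end{proof}

\section{The law for the nonlinear eigenvalue}\label{S:law}

In this section $\sigma$ need not be equal to $s_c$, and the points $y_j$ satisfy $Y\lesssim\ell$. We consider functions $F$ such that, for some $F^0$,
\begin{equation}\label{adm}
\|\ee^{pS}F\|_{q'}\le b^{-C},\qquad\|F-F^0\|_{q'}\le\ee^{-\frac cb},\qquad|F^0|\lesssim\sum_j\ee^{-p\mu|x-y_j|}.
\end{equation}
Since $p\mu>1$, we have $|\cB F^0|\lesssim\int\ee^{|x|}|F^0|\lesssim\ee^Y$.

\begin{lemma}\label{le:bil}
If $F_1,F_2$ satisfy \eqref{adm} and $z\in\D$, then
\[
\ee^{\frac{\pi z}b}\langle\cE(z)F_1,F_2\rangle=\int_{\Sp}\cB F_1^0\,\overline{\cB F_2^0}+O\big(b^{\frac12}\ee^{2Y}\big).
\]
\end{lemma}
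\begin{proof}
On $|x|>\ell^2$, the $L^{q'}$ norm of $\ee^SF_i$ and the $L^1$ norm of $\ee^{|x|}F_i^0$ are smaller than any power of $b$. On $|x|\le\ell^2$, the same is true for the $L^{q'}$ norm of $\ee^S(F_i-F_i^0)$. By \eqref{ag2} we may replace $F_i$ by $F_i^0\mathbf 1_{|x|\le\ell^2}$, and Lemma~\ref{le:kernel} applies.
\end{proof}

\begin{proposition}\label{pr:law}
Suppose that $P=\cR(1+\ii b\sigma)f(P)$ and that $(\sigma,P)$ has a core $V$. Then $\|\ee^SP\|_q\le b^{-C}$ and
\[
b\sigma\ee^{\frac\pi b}\big(\|V\|_2^2+O(b)\big)=\int_{\Sp}|\kappa_V|^2+O\big(b^{\frac12}\ee^{2Y}\big).
\]
\end{proposition}
\begin{proof}
For small $t>0$, \eqref{core} gives $\|\ee^{tS}P\|_q\le b^{-C}$. By \eqref{ag1}, this bound for $t$ implies it for $\min(pt,1)$. After finitely many steps we reach $t=1$. So $F=f(P)$ satisfies \eqref{adm} with $F^0=f(V)$.

For any solution of \eqref{eq:int}, the number $\langle\cR(\omega+\ii b\sigma)F,F\rangle=\|P\|_q^q$ is real, while $\Im\langle\cR(\omega)F,F\rangle=\langle\cE(\omega)F,F\rangle$. Subtracting, we obtain the flux identity
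\begin{equation}\label{flux}
b\sigma\cD=\cN,\qquad\cN=\langle\cE(\omega)F,F\rangle,\qquad\cD=-\int_0^1\big(\cR'(\omega+\ii tb\sigma)F,F\big)dt .
\end{equation}
Take $\omega=1$. We have $(\cR^\flat)'=-(\cR^\flat)^2$, and $\cR^\flat(1)F=V+O(\ee^{-c/b})$ in $H^1$. Thus \eqref{ag3} gives $\cD=\|V\|_2^2+O(\ee^{-c/b})$. Lemma~\ref{le:bil} gives $\cN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Only \eqref{univ} remains. Let $V$ be the core given by Proposition~\ref{pr:comp}. Splitting $\R^d$ according to the nearest center and using dominated convergence, we get, uniformly in $\theta$,
\begin{equation}\label{far}
\kappa_V(\theta)=\sum_j\ee^{\theta\cdot y_j}\big(\kappa_{U_j}(\theta)+o(1)\big).
\end{equation}
We may assume that $Y$ is bounded or tends to infinity, and that the directions of the $y_j$ and of the $y_i-y_j$ converge. For almost every $\theta$, one exponential in \eqref{far} dominates the others. By Lemma~\ref{le:sol}(ii), $\liminf\ee^{-\max_j\theta\cdot y_j}|\kappa_V(\theta)|>0$ almost everywhere. Apply Fatou's lemma on a small cap around the direction of the farthest center. For every $\tau>0$ and large $n$, we obtain
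\[
c_\tau\ee^{2(1-\tau)Y}\le\int_{\Sp}|\kappa_V|^2\le C\ee^{2Y}.
\]
As $Y\lesssim\ell$, the error term in Proposition~\ref{pr:law} is negligible, and \eqref{univ} follows.
\end{proof}

\section{Solutions of the truncated equation}\label{S:trunc}

Fix $k\ge1$, with $k\le2$ if $d\ge2$. In this section and the next, $(b,p)$ is close to $(0,p_*)$, and limits refer to $(b,p)\to(0,p_*)$. The equation $\Gamma(U)=0$ is invariant under $\mathbf G=U(1)\times O(d)$. We call \emph{axial} the functions that are radial in $(x_2,\dots,x_d)$; for $d=1$, all functions are axial.

\begin{proposition}\label{pr:U}
There are real axial solutions $U=U_b\in H^1$ of $\Gamma(U)=0$, continuous in $b$, even in $x_1$, and radial if $k=1$. They satisfy $U-\sum_{j=1}^kQ(\cdot-y_j)\to0$ in $H^1$, where $y_j=t_je_1$, $t_{k+1-j}=-t_j$ and $t_{j+1}-t_j\sim2\ell$. In addition:
\begin{enumerate}
\item[\rm(a)] $|U|+|\nabla U|\lesssim\sum_j\ee^{-\mu|x-y_j|}$ and $\int_{\Sp}|\kappa_U|^2\gtrsim\ell^{-d}\ee^{2Y}$.
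\item[\rm(b)] Let $\cL=\Gamma'(U)$ and let $\cK$ be the tangent space to the orbit $\mathbf GU$ at $U$. Then $\dist_{H^1}(v,\cK)\lesssim b^{-2}\|\cL v\|_{H^{-1}}$ for all $v\in H^1$.
\item[\rm(c)] Let $V$ be $o(1)$-close in $H^1$ to a sum of $k$ ground states with mutually diverging centers of size $O(\ell)$. If $\|\Gamma(V)\|_{H^{-1}}\le\ee^{-c/b}$, then $\dist_{H^1}(V,\mathbf GU)\le\ee^{-c/(2b)}$.
\end{enumerate}
Finally, $\int_{\Sp}|\kappa_U|^2\sim kC_{d,k}\|Q\|_2^2\,(b^2\ell^d)^{1-k}$ for some $C_{d,k}>0$, with $C_{d,1}=\kappa^2/N_c$.
\end{proposition}

\subsection{Finite dimensional reduction}
We use the reduction of \cite{FW}; see \cite{KaW} for clusters at a maximum of a potential. We need it with arbitrary phases and with $\mathcal C^1$ error bounds.

Let $Q_p$ be the ground state for the exponent $p$. It depends continuously on $p$, and the kernel of $-\Delta+1-f'(Q_p)$ is spanned by $\ii Q_p$ and the $\partial_mQ_p$ (see \cite{CGNT,Kwong}). Set
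\[
\lambda=\tfrac14b^2\|Q_p\|_2^2,\qquad J(|y|)=\int Q_p^p(x)Q_p(x-y)\,dx,\qquad\nu=\tfrac18\min(1,p_*-1).
\]
The asymptotics of $Q_p$ and dominated convergence give, uniformly in $p$,
\[
(-1)^mJ^{(m)}(r)\sim C_p\,r^{-\frac{d-1}2}\ee^{-r}\quad\text{as }r\to\infty,\qquad0\le m\le3,
\]
with $C_p>0$ continuous in $p$.

Consider parameters $\xi=(y_j,\gamma_j)_{j\le k}$ with $|y_j|\lesssim\ell$ and $L=\min_{i\ne j}|y_i-y_j|$ large ($L=\infty$ if $k=1$). If $d=1$, we order the $y_j$ increasingly. Let
\[
w_j=\ee^{\ii\gamma_j}Q_p(\cdot-y_j),\quad W=\sum_jw_j,\quad Z_a=\partial_{\xi_a}W,\quad\varepsilon=b^{\frac32}+\ee^{-(\frac12+\nu)L},
\]
\[
\cF(\xi)=\frac\lambda2\sum_j|y_j|^2+\sum_{n<k}\cos(\gamma_{n+1}-\gamma_n)J(|y_{n+1}-y_n|).
\]

\begin{lemma}\label{le:LS}
There is a $\mathbf G$-equivariant $\mathcal C^1$ map $\xi\mapsto\phi\in H^1$ such that $\phi\perp Z_a$ for all $a$, $\Gamma(W+\phi)\in\Span(Z_a)$ and $\|\phi\|_{H^1}+\|\partial_\xi\phi\|_{H^1}\lesssim\varepsilon$. Any small $\tilde\phi$ orthogonal to the $Z_a$ satisfies $\|\tilde\phi-\phi\|_{H^1}\lesssim\|\Gamma(W+\tilde\phi)\|_{H^{-1}}$. The functions $\Theta_a(\xi)=-(\Gamma(W+\phi),Z_a)$ satisfy
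\begin{equation}\label{red}
|\Theta-\nabla\cF|+|D\Theta-D^2\cF|\lesssim\varepsilon^2 .
\end{equation}
\end{lemma}
\begin{proof}
For $v$ orthogonal to the $Z_a$, we have
\begin{equation}\label{coer}
\|v\|_{H^1}\lesssim\dist_{H^{-1}}\big(\Gamma'(W)v,\Span(Z_a)\big).
\end{equation}
Indeed, take a normalized sequence violating \eqref{coer}, with $b\to0$ and $L\to\infty$. Testing with the $Z_a$ shows that $\Gamma'(W)v\to0$. The weak limit of $v(\cdot+y_j)$ belongs to the kernel of the linearized operator and is orthogonal to it, so it vanishes. Then $f'(W)v\to0$ in $H^{-1}$, and so $v\to0$, a contradiction.

Let $u_1\ge u_2$ be, at each point, the two largest of the $|w_j|$, with $u_2=0$ if $k=1$. Since $u_1u_2\lesssim\ee^{-L}$,
\begin{equation}\label{over}
\int\big(u_1^{p-1}u_2^2+u_1u_2^p\big)\le2\int(u_1u_2)^{1+2\nu}u_1^{p-1-4\nu}\lesssim\varepsilon^2 .
\end{equation}
Hence $\Gamma(W)=O(\cV u_1+u_1^{p-1}u_2)$ is $O(\varepsilon)$ in $L^2$. By \eqref{coer}, the Fredholm alternative and the contraction principle, we obtain the map $\phi$, the bound $\|\phi\|_{H^1}\lesssim\varepsilon$ and the claim on $\tilde\phi$. Equivariance follows from uniqueness.

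Let $V=W+\phi$ and $g_j=V-w_j$. We regard
\[
N_j=f(V)-\sum_if(w_i)-f'(w_j)g_j
\]
as a function of $w_1,\dots,w_k,\phi\in\mathbb C$. Its derivatives are $f'(V)-f'(w_j)$ in $\phi$, $f'(V)-f'(w_i)-f'(w_j)$ in $w_i$ for $i\ne j$, and $f'(V)-f'(w_j)-f''(w_j)g_j$ in $w_j$. With $v_i=u_i+|\phi|$, we claim that
\begin{equation}\label{Nj}
|w_j|\Big(|N_j|+\sum_i|w_i||\partial_{w_i}N_j|\Big)\lesssim v_1^{p-1}v_2^2+u_1u_2^p,\qquad|w_j||\partial_\phi N_j|\lesssim v_1^{p-1}v_2 .
\end{equation}
Where $v_2\ge u_1/(2k)$, we have $v_1\lesssim v_2$, and \eqref{Nj} follows by homogeneity. Elsewhere, expand $f(V)$ and $f'(V)$ around the largest of the $w_i$. If this is $w_j$, the terms of order zero and one in $g_j$ cancel in $N_j$ and $\partial_{w_j}N_j$, and the term of order zero cancels in the other derivatives. If not, then $|w_j|\le u_2$, and the cancellation of the terms of order zero suffices. This proves \eqref{Nj}. By \eqref{over}, its right-hand sides are $O(\varepsilon^2)$ in $L^1$ and $O(\varepsilon)$ in $H^{-1}$ respectively.

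Let $\xi_a$ be one of the parameters of $w_j$, so that $|Z_a|+|\partial_\xi Z_a|\lesssim|w_j|$ and $(-\Delta+1-f'(w_j))Z_a=0$. Then $\Gamma'(V)Z_a=-\cV Z_a-\partial_\phi N_j\,Z_a$ is $O(\varepsilon)$ in $H^{-1}$. Differentiating the relations that define $\phi$ and using \eqref{coer}, we get $\|\partial_\xi\phi\|_{H^1}\lesssim\varepsilon$. Moreover,
\[
\Theta_a=(\cV w_j,Z_a)+\sum_{i\ne j}(f(w_i),Z_a)+(\cV g_j,Z_a)+(N_j,Z_a).
\]
The first two terms equal $\partial_{\xi_a}\cF$ up to $O(\ee^{-c/b}+\ee^{-2L})$. The third is $O(b^2\ell^2\varepsilon)$, and the last is $O(\varepsilon^2)$ by \eqref{Nj}. These three bounds also hold after one derivative in $\xi$, which proves \eqref{red}.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:U}}
Write $y_j=(t_j,y_j')\in\R\times\R^{d-1}$ and $r_n=t_{n+1}-t_n$.

\medskip
\textbf{Step 1.} Existence. The function $\cF_0(t)=\frac\lambda2\sum t_j^2+\sum J(r_n)$ satisfies $D^2\cF_0\ge\lambda$ on the convex set where all the $r_n$ exceed a large constant. Let $t^*$ be its minimizer on $\{r_n\ge\ell\}$. Comparison with gaps equal to $3\ell$ gives $\cF_0(t^*)\lesssim b^2\ell^2$. So $|t^*|\lesssim\ell$ and $t^*$ is an interior point. Thus $\sum t_j^*=0$ and $J'(r_n^*)=\lambda\sum_{j\le n}t_j^*$, which is of size $b^2\ell$. It follows that
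\begin{equation}\label{gaps}
r_n^*\sim2\ell,\qquad J(r_n^*)\sim n(k-n)\lambda\ell .
\end{equation}
Let $\xi^*=(t_j^*e_1,0)_j$. Within distance $1$ of $\xi^*$, we have $\varepsilon^2\lesssim b^{2+3\nu}$ and $|D^3\cF|\lesssim b^2\ell$.

If all $y_j'$ and $\gamma_j$ vanish, then $\phi$ is real and axial, so only the $t$-components of $\Theta$ can be non zero. By \eqref{red}, they form a strongly monotone map of $t$ with constant $\lambda/2$, which is $O(b^{2+3\nu})$ at $t^*$. This map has a unique zero near $t^*$, at distance $O(b^{3\nu})$. Call $\xi_b$ the corresponding parameter and set $U=W+\phi$. Then $\Gamma(U)=0$. Continuity in $b$ and the symmetries follow from uniqueness.

The pointwise bound in (a) follows by comparison, as for \eqref{ptw}. As in \eqref{far}, $\kappa_U(\theta)=(\kappa+o(1))\sum_j\ee^{t_j\theta_1}$, which completes (a). For $k\ge2$ and $r=t_k-t_1$, we deduce that $\int|\kappa_U|^2$ is asymptotic to a constant times $r^{-\frac{d-1}2}\ee^r$. The last claim of the proposition then follows from \eqref{gaps}.

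\medskip
\textbf{Step 2.} Proof of (b). Let $\Pi$ be the space of variations $(\tau_j,u_j,\vartheta_j)_j$ of $(t_j,y_j',\gamma_j)_j$ such that $\sum\vartheta_j=0$ and all the $u_j$ are equal. Since $d=1$ or $k\le2$, it is a complement of the tangent space to $\mathbf G\xi_b$. On $\Pi$, the Hessian $D^2\cF(\xi^*)$ is the block diagonal form
\[
D^2\cF_0(t^*)(\tau,\tau)+\lambda\sum_j|u_j|^2-\sum_nJ(r_n^*)(\vartheta_{n+1}-\vartheta_n)^2 .
\]
Each block is definite, with eigenvalues of modulus $\gtrsim b^2$. By \eqref{red}, for $|\xi-\xi^*|\le b^\nu$,
\begin{equation}\label{jac}
D\Theta(\xi)=D^2\cF(\xi^*)+o(b^2),\qquad|D^2\cF(\xi^*)\zeta|\gtrsim b^2|\zeta|\quad\text{for }\zeta\in\Pi .
\end{equation}
Modulo $\cK$, any $v\in H^1$ is of the form $\zeta\cdot\partial_\xi(W+\phi)+v^\perp$, with $\zeta\in\Pi$ and $v^\perp$ orthogonal to the $Z_a$. Since $\Gamma(U)=0$, the operator $\cL$ maps the first term into $\Span(Z_a)$. By \eqref{coer}, $\|v^\perp\|_{H^1}\lesssim\|\cL v\|_{H^{-1}}$. Testing $\cL v$ with the $Z_a$ then gives $|D\Theta(\xi_b)\zeta|\lesssim\|\cL v\|_{H^{-1}}$, and \eqref{jac} proves (b).

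\medskip
\textbf{Step 3.} Proof of (c). By the implicit function theorem, $V=W+\tilde\phi$ for some $\xi$, with $L\to\infty$ and $\tilde\phi=o(1)$ orthogonal to the $Z_a$. By Lemma~\ref{le:LS}, $\tilde\phi-\phi$ and $\Theta(\xi)$ are $O(\ee^{-c/b})$. Hence $\nabla\cF(\xi)=O(\varepsilon^2)$. After a rotation, all the $y_j'$ are equal and the $t_j$ increase. Summing the equations over all $j$, and over $j\le n$, we obtain $\lambda\sum y_j=O(\varepsilon^2)$ and
\[
\cos(\gamma_{n+1}-\gamma_n)J'(r_n)=\lambda\sum_{j\le n}t_j+O(\varepsilon^2),\qquad\sin(\gamma_{n+1}-\gamma_n)J(r_n)=O(\varepsilon^2).
\]
For the smallest gap this gives $J(L)\lesssim b^2\ell+\varepsilon^2$. Thus $J(L)\lesssim b^2\ell$ and $\varepsilon^2\lesssim b^{2+3\nu}$. Therefore $\sum y_j=O(b^{3\nu})$, and $\sum_{j\le n}t_j\le-1$ for $n<k$.

Since $J'<0$, each cosine is positive and each tangent is $O(b^{3\nu})$. After a change of phase, $\sum\gamma_j=0$ and $\gamma_j=O(b^{3\nu})$. It follows that $\nabla\cF_0(t)=O(b^{2+3\nu})$, and by convexity $t-t^*=O(b^{3\nu})$. So $\xi-\xi_b$ belongs to $\Pi$ and is $O(b^{3\nu})$. By \eqref{jac}, $|\xi-\xi_b|\lesssim b^{-2}|\Theta(\xi)|$, which proves (c).\qed

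\section{Matching}\label{S:match}

We now connect $U_b$ to an outgoing solution on $\R^d$. The exponent $p$ is fixed, and $b$ ranges over an interval $(0,b_0]$ independent of $p$.

\begin{proposition}\label{pr:match}
For each $b$, the equation $P=\cR(1+\ii b\sigma)f(P)$ has a solution $(\sigma,P)=(\Sigma(b),P_b)$ with core $U_b$, and $P_b$ has the spatial symmetries of $U_b$. There is $N'$ such that any solution with $|\sigma|+\|P-U_b\|_q\le b^{N'}$ satisfies $\sigma=\Sigma(b)$ and $P\in\mathbf GP_b$. Moreover, $\Sigma$ is differentiable and
\begin{equation}\label{Sigma}
\Sigma(b)\sim\frac{\ee^{-\pi/b}}{b\|U_b\|_2^2}\int_{\Sp}|\kappa_{U_b}|^2,\qquad\frac{\Sigma'(b)}{\Sigma(b)}\sim\frac\pi{b^2}.
\end{equation}
\end{proposition}
\begin{proof}
We write $U=U_b$ and $\cR^\flat=\cR^\flat(1)$, so that $U=\cR^\flat f(U)$.

\textbf{Step 1.} The linearized problem. For $h\in L^q$ with $h\perp\cK$ and $\sigma\in\R$, set
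\begin{align*}
\cT_\omega(h,\sigma)&=U+h-\cR(\omega+\ii b\sigma)f(U+h),\\
\cA(h,\sigma)&=h-\cR^\flat\big(f'(U)h-\ii b\sigma U\big).
\end{align*}
By (a) and \eqref{ag3}, both $\cT_1(0,0)$ and $D\cT_1(0,0)-\cA$ are $O(\ee^{-c/b})$.

The equation $\cA(h,\sigma)=g$ means that $h=g+v$, where $v\in H^1$ and
\[
\cL v+\ii b\sigma U=f'(U)g .
\]
Testing with $\ii U\in\ker\cL$ gives $|\sigma|\lesssim b^{-1}\|g\|_q$, and (b) then bounds $\dist(v,\cK)$. The space $\cK$ is spanned by $\ii U$ and, when $k=2$ and $d\ge2$, by the $(x_1\partial_m-x_m\partial_1)U$. These functions are orthogonal, of norm $\gtrsim1$ in $L^2$ and $\lesssim\ell$ in $L^q\cap L^{q'}$. As $h\perp\cK$, we obtain
\begin{equation}\label{Ainv}
\|h\|_q+|\sigma|\le b^{-C}\|\cA(h,\sigma)\|_q .
\end{equation}
On axial functions the kernel of $\cL$ is $\R\ii U$, so $\cA$ is onto in this class by the Fredholm alternative.

\textbf{Step 2.} Existence and uniqueness. The map $f:L^q\to L^{q'}$ has a locally H\"older continuous derivative. By \eqref{Ainv}, there is $N$ such that $\cT_1$ is injective on the ball $\|h\|_q+|\sigma|\le b^N$. By the contraction principle, it has an axial zero of size $O(\ee^{-c/b})$. This defines $P_b=U+h$ and $\Sigma(b)$. Injectivity gives the symmetries. Proposition~\ref{pr:law} and (a) give the first part of \eqref{Sigma}.

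Let $(\sigma,P)$ be a solution as in the statement. Choose $g\in\mathbf G$ maximizing $(P,gU)$. Then $g^{-1}P-U\perp\cK$ and
\[
\tfrac12\|gU-U\|_2^2\le(P-U,gU-U)\lesssim b^{N'} .
\]
As $U$ is bounded, $\|g^{-1}P-U\|_q\lesssim b^{N'/q}$. For $N'$ large, injectivity gives $g^{-1}P=P_b$ and $\sigma=\Sigma(b)$.

\textbf{Step 3.} Variation of the frequency. We keep $b$ fixed and vary $\omega$. The implicit function theorem gives a $\mathcal C^1$ curve $(\sigma(\omega),P(\omega))$ of axial solutions of \eqref{eq:int}, for $\omega$ near $1$. Scaling turns each of them into a solution with parameters $(b/\omega,1)$ and the same $\sigma$. By Step 2 and the continuity of $b\mapsto U_b$, we have $\sigma(\omega)=\Sigma(b/\omega)$. Denoting $\partial_\omega|_{\omega=1}$ by a dot, we get $\dot\sigma=-b\Sigma'(b)$.

Let $\tilde U$ be the real axial solution of $\cL\tilde U=-U$. Then $\cA(\tilde U,0)=-\cR^\flat U$. By (a),
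\[
\cL\big(\tfrac2{p-1}U+x\cdot\nabla U\big)+2U=(2\cV+x\cdot\nabla\cV)U=O(b^2\ell^2)\quad\text{in }L^2 .
\]
So (b) gives $\|\tilde U\|_{H^1}\lesssim\ell^2$. Elliptic regularity and comparison then give $|\tilde U|\lesssim\ell^2\sum\ee^{-\mu|x-y_j|}$.

Let $F=f(P)$ and $\dot F=f'(P)\dot P$. Differentiating \eqref{eq:int}, we get
\begin{equation}\label{Pdot}
\dot P=\cR\dot F+(1+\ii b\dot\sigma)\cR'F .
\end{equation}
By \eqref{ag3}, $\cR'F=-\cR^\flat U+O(\ee^{-c/b})$. Thus \eqref{Ainv} yields $\|\dot P-\tilde U\|_q+|\dot\sigma|\le\ee^{-c/b}$, and so $\|\ee^{tS}\dot P\|_q\le b^{-C}$ for small $t>0$. Since $\|\ee^SP\|_q\le b^{-C}$, this bound implies $\|\ee^{(t+p-1)S}\dot F\|_{q'}\le b^{-C}$. By \eqref{Pdot} and \eqref{ag1}, it then holds with $\min(t+p-1,1)$ in place of $t$. After finitely many steps, we find that $\ell^{-2}\dot F$ satisfies \eqref{adm}, with $F^0=\ell^{-2}f'(U)\tilde U$.

\textbf{Step 4.} Monotonicity. We differentiate \eqref{flux}. By \eqref{ag3}, $\cR$ may be replaced by $\cR^\flat(z)$ in $\dot\cD$, so $|\dot\cD|\lesssim\ell^2$, while $\cD\gtrsim1$. The main term in Lemma~\ref{le:bil} does not depend on $z$. Hence the Cauchy formula on $\D$ gives
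\[
\partial_z\big(\ee^{\frac{\pi z}b}\langle\cE(z)F,F\rangle\big)\big|_{z=1}=O\big(b^{-\frac12}\ee^{2Y}\big).
\]
The same lemma gives $\ee^{\pi/b}\langle\cE(1)\dot F,F\rangle=O(\ell^2\ee^{2Y})$ and, with (a), $\ee^{\pi/b}\cN\gtrsim\ell^{-d}\ee^{2Y}$. Therefore
\[
\frac{\dot\sigma}\sigma=\frac{\dot\cN}\cN-\frac{\dot\cD}\cD=-\frac\pi b+O\big(b^{-\frac12}\ell^d\big),
\]
which is the second part of \eqref{Sigma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
Fix $k$ as in Section~\ref{S:trunc}. By \eqref{Sigma}, $\Sigma$ is strictly increasing on $(0,b_0]$, tends to $0$ at $0$, and satisfies $\Sigma(b)\gtrsim\ee^{-\pi/b}$ uniformly in $p$. For $p>p_*$ close to $p_*$, the equation $\Sigma(b)=s_c$ thus has exactly one root $b_k$, and $b_k\to0$. By Lemma~\ref{le:duh}, $\Psi_k=\ee^{-\ii b_k|x|^2/4}P_{b_k}$ defines a profile. It has the stated symmetries and law.

The difference $\Psi_k-\sum Q(\cdot-t_je_1)$ tends to $0$ in $L^q$. By \eqref{E0}, $\|\nabla\Psi_k\|_2^2\to k\|\nabla Q\|_2^2$, so it also tends to $0$ in $\dot H^1$. By Remark~\ref{rk}, Theorem~\ref{th:2} and \eqref{poh}, $\mm(\Psi_k)\to k\|Q\|_2^2$.

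Now consider any sequence of profiles with $p\downarrow p_*$ and bounded mass. If $d\ge2$, assume in addition that $\limsup\mm\le2\|Q\|_2^2$. Apply Proposition~\ref{pr:comp}. By Lemma~\ref{le:sol}(i), all the $U_j$ are ground states, and $k\le2$ if $d\ge2$. By Proposition~\ref{pr:U}(c), the core, and hence $P$, is exponentially close to $\mathbf GU_b$. Proposition~\ref{pr:match} gives $s_c=\Sigma(b)$ and $P\in\mathbf GP_b$. So $b=b_k$, and along a subsequence the profiles are equivalent to $\Psi_k$.

For $d=1$, it follows by contradiction that, for $p$ close to $p_*$, any profile with $\mm\le\Lambda\|Q\|_2^2$ is equivalent to some $\Psi_k$ with $k\le\Lambda$. For $d\ge2$, it follows that there are $\Lambda_d\in(2,3)$ and $\epsilon>0$ such that any profile with $\mm\le\Lambda_d\|Q\|_2^2$ and $0<p-p_*<\epsilon$ is equivalent to $\Psi_1$ or $\Psi_2$. Since $\mm(\Psi_k)\to k\|Q\|_2^2$ and $\Lambda$ is not an integer, the count follows.

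Finally, by \eqref{BMR}, Remark~\ref{rk} and Theorem~\ref{th:2}, the mass of the profile of \cite{BMR} tends to $\|Q\|_2^2$. This profile is therefore $\Psi_1$, up to a phase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
For radial profiles with $d\ge2$, a bubble with $|y_j|\to\infty$ would produce arbitrarily many others by rotation. Hence $k=1$ and $y_1$ is bounded, and we may take $y_1=0$.

For the converse, we restrict all spaces to radial functions. As $(b,p)\to(0,p_*)$, the operator $\cR^\flat(1):H^{-1}\to H^1$ converges strongly to $(1-\Delta)^{-1}$. The operator $f'(U):H^1\to H^{-1}$ is compact and continuous in $p$. So $I-\cR^\flat(1)f'(U)$ converges in norm on $H^1$. The kernel of the limit is $\R\ii U$, by assumption for the real part and by ODE uniqueness for the imaginary part.

The contraction principle among real functions gives solutions $U_b\to U$ of $\Gamma(U_b)=0$, continuous in $b$. Moreover, for $V$ near $U$, the operator $\Gamma'(V)$ is close to $\Gamma'(U)$, which is uniformly bounded below on $(\ii U)^\perp$. This gives (b) of Proposition~\ref{pr:U}, and it gives (c) for $V$ close to $U$. The decay in (a) holds with $k=1$ and $y_1=0$ by comparison, and $\kappa_{U_b}\to\kappa_U\ne0$ by Lemma~\ref{le:sol}(ii).

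The proof of Proposition~\ref{pr:match} uses only these properties, so it applies in the radial class. As in the proof of Theorem~\ref{th:1}, the unique root of $\Sigma(b)=s_c$ gives a radial profile converging to $U$ in $\dot H^1$. Any sequence of radial profiles with $\omega=1$ converging to $U$ in $\dot H^1$ has radial cores converging to $U$, by Remark~\ref{rk} and Proposition~\ref{pr:comp}. By (c) and Proposition~\ref{pr:match}, it eventually coincides with this profile up to a phase. The existence of $\epsilon_1$ follows by contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agmon} Agmon, S., \emph{Lectures on exponential decay of solutions of second-order elliptic equations.} Princeton University Press, 1982.

\bibitem{BMR} Bahri, Y.; Martel, Y.; Rapha\"el, P., Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations, \emph{Ann. Henri Poincar\'e} \textbf{22} (2021), 1701--1749.

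\bibitem{BCR} Budd, C. J.; Chen, S.; Russell, R. D., New self-similar solutions of the nonlinear Schr\"odinger equation with moving mesh computations, \emph{J. Comput. Phys.} \textbf{152} (1999), 756--789.

\bibitem{Carles} Carles, R., Nonlinear Schr\"odinger equations with repulsive harmonic potential and applications, \emph{SIAM J. Math. Anal.} \textbf{35} (2003), 823--843.

\bibitem{CW} Cazenave, T.; Weissler, F. B., Asymptotically self-similar global solutions of the nonlinear Schr\"odinger and heat equations, \emph{Math. Z.} \textbf{228} (1998), 83--120.

\bibitem{CGNT} Chang, S.-M.; Gustafson, S.; Nakanishi, K.; Tsai, T.-P., Spectra of linearized operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} \textbf{39} (2007/08), 1070--1111.

\bibitem{C1} Chapman, S. J.; Kavousanakis, M.; Charalampidis, E. G.; Kevrekidis, I. G.; Kevrekidis, P. G., Multi-hump collapsing solutions in the nonlinear Schr\"odinger problem: existence, stability and dynamics, arXiv:2504.09746.

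\bibitem{C2} Chapman, S. J.; Kavousanakis, M.; Charalampidis, E. G.; Kevrekidis, I. G.; Kevrekidis, P. G., Blowup of multi-peaked waveforms in the two-dimensional nonlinear Schroedinger model, arXiv:2607.25898.

\bibitem{DF} Dahne, J.; Figueras, J.-L., Self-similar singular solutions to the nonlinear Schr\"odinger and the complex Ginzburg--Landau equations, arXiv:2410.05480.

\bibitem{DL} Donninger, R.; Lichtnecker, L., Self-similar blowup for mass supercritical Schr\"odinger equations, arXiv:2509.16600.

\bibitem{DS} Donninger, R.; Sch\"orkhuber, B., Self-similar blowup for the cubic Schr\"odinger equation, arXiv:2406.16597.

\bibitem{FW} Floer, A.; Weinstein, A., Nonspreading wave packets for the cubic Schr\"odinger equation with a bounded potential, \emph{J. Funct. Anal.} \textbf{69} (1986), 397--408.

\bibitem{FH} Froese, R.; Herbst, I., Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators, \emph{Comm. Math. Phys.} \textbf{87} (1982), 429--447.

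\bibitem{HL} Holmer, J.; Liu, C., Blow-up for the 1D nonlinear Schr\"odinger equation with point nonlinearity II: supercritical blow-up profiles, arXiv:1708.03375.

\bibitem{JP} Johnson, R.; Pan, X., On an elliptic equation related to the blow-up phenomenon in the nonlinear Schr\"odinger equation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{123} (1993), 763--782.

\bibitem{KaW} Kang, X.; Wei, J., On interacting bumps of semi-classical states of nonlinear Schr\"odinger equations, \emph{Adv. Differential Equations} \textbf{5} (2000), 899--928.

\bibitem{KW} Kavian, O.; Weissler, F. B., Self-similar solutions of the pseudo-conformally invariant nonlinear Schr\"odinger equation, \emph{Michigan Math. J.} \textbf{41} (1994), 151--173.

\bibitem{KL} Kopell, N.; Landman, M., Spatial structure of the focusing singularity of the nonlinear Schr\"odinger equation: a geometrical analysis, \emph{SIAM J. Appl. Math.} \textbf{55} (1995), 1297--1323.

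\bibitem{Kwong} Kwong, M. K., Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, \emph{Arch. Rational Mech. Anal.} \textbf{105} (1989), 243--266.

\bibitem{Li1} Li, Z., On stability of self-similar blowup for mass supercritical NLS, arXiv:2304.02078.

\bibitem{Li2} Li, Z., Mode stability for self-similar blowup of slightly supercritical NLS, I and II, arXiv:2507.11248 and arXiv:2507.11259.

\bibitem{MR} Merle, F.; Rapha\"el, P., On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation, \emph{Invent. Math.} \textbf{156} (2004), 565--672.

\bibitem{MRS} Merle, F.; Rapha\"el, P.; Szeftel, J., Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations, \emph{Geom. Funct. Anal.} \textbf{20} (2010), 1028--1071.

\bibitem{RK} Rottsch\"afer, V.; Kaper, T. J., Blowup in the nonlinear Schr\"odinger equation near critical dimension, \emph{J. Math. Anal. Appl.} \textbf{268} (2002), 517--549.

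\bibitem{RK2} Rottsch\"afer, V.; Kaper, T. J., Geometric theory for multi-bump, self-similar, blowup solutions of the cubic nonlinear Schr\"odinger equation, \emph{Nonlinearity} \textbf{16} (2003), 929--961.

\bibitem{SS} Sulem, C.; Sulem, P.-L., \emph{The nonlinear Schr\"odinger equation. Self-focusing and wave collapse.} Springer, New York, 1999.

\bibitem{W} Weinstein, M. I., Nonlinear Schr\"odinger equations and sharp interpolation estimates, \emph{Comm. Math. Phys.} \textbf{87} (1983), 567--576.

\end{thebibliography}
\end{document}
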